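# On the isodiametric inequality in projective spaces, compact groups and Grassmannians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a real, complex or quaternionic projective space, or the Cayley plane. Let $A\subset X$ have diameter $D<\operatorname{diam}X$. Then the volume of $A$ is at most the volume of a ball of radius $D/2$, and only balls give equality. For an explicit range of diameters we prove the same inequality for every bi-invariant Finsler metric on a compact Lie group, and for the largest Jordan angle on a complex Grassmannian.

We solve the isodiametric problem for all projective spaces and all diameters, and we obtain sharp partial results in higher rank.

**1. Projective spaces.** Let $\mathbb F=\mathbb R,\mathbb C,\mathbb H$ and $n\ge3$, or let $\mathbb F=\mathbb O$ and $n=3$. Put
$$\beta=\dim_{\mathbb R}\mathbb F,\qquad N=\beta n/2,\qquad \kappa=\beta(n-2)/4 .$$
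Let $\mathcal J$ be the Jordan algebra of Hermitian $n\times n$ matrices over $\mathbb F$, with the scalar product $\langle a,b\rangle=\operatorname{Re}\operatorname{tr}ab$. The projective space $X=\mathbb FP^{n-1}$ is the set of idempotents of trace 1 in $\mathcal J$. The distance is the angle given by
$$\langle p,q\rangle=\cos^2d(p,q),\qquad 0\le d\le\pi/2 .$$

On any compact symmetric space, $|\cdot|$ denotes the invariant probability measure, and $\sigma_m$ denotes the geodesic symmetry at $m$. The volume $V(r)$ of a ball of radius $r$ in $\mathbb FP^{n-1}$ satisfies
$$V'(r)=\mathrm{const}\cdot\sin^{\beta(n-1)-1}r\,\cos^{\beta-1}r,\qquad \frac{V''}{V'}=\frac{4\kappa}{\sin2r}+(2N-2)\cot2r. \tag{1}$$

**2. Groups and Grassmannians.** Let $G\subset\mathrm U(n)$ be a closed connected subgroup. Let $\ell$ be an $\operatorname{Ad}$-invariant norm on its Lie algebra $\mathfrak g$, scaled so that $\ell$ is not less than the operator norm. The corresponding bi-invariant Finsler distance is
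$$d_\ell(x,y)=\min\{\ell(v):\ v\in\mathfrak g,\ \exp v=x^{-1}y\}.$$

On the Grassmannian $\mathrm{Gr}_k(\mathbb C^n)$, $k\le n/2$, we measure distance by the largest Jordan angle.

For the triangle inequalities on classical groups and Grassmannians, see [NS], [Ner]. For a general $G$, the geodesics of a smooth strongly convex $\ell$ are translates of one-parameter subgroups, and other norms are limits of these. Thus a ball of radius $D/2$ has diameter at most $D$, and the bounds below are attained.

**3. The results.** All sets are assumed measurable.

**Theorem A.** *Let $0<D<\pi/2$, and let $A\subset\mathbb FP^{n-1}$ have diameter at most $D$. Then*
$$|A|\le V(D/2).$$
*Equality holds only if the closure of $A$ is a ball of radius $D/2$.*

**Theorem B.** *Let $A\subset G$ have $d_\ell$-diameter at most $D<\pi/2$. Then $|A|$ is at most the measure of the closed $d_\ell$-ball of radius $D/2$.*

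**Theorem C.** *Let $A\subset\mathrm{Gr}_k(\mathbb C^n)$ have diameter at most $D<2\arcsin(1-1/\sqrt2)\approx34^\circ$. Then $|A|$ is at most the measure of the ball of radius $D/2$.*

**Remark.** Theorem A covers every diameter below that of the whole space. Theorems B and C do not, and we leave larger diameters open there.

The proof of Theorem A has two steps. First, the ratio of $|A|$ to the volume of the competing ball does not decrease when $A$ is thickened. Second, this ratio is at most 1 in the limit where the diameter reaches $\pi/2$. Theorems B and C follow from a Crofton type formula.

Passing to the closure preserves the diameter. So we assume from now on that $A$ is compact and $|A|>0$.

**4. Kantorovich potentials.** Let $c$ be a smooth symmetric function on a neighborhood of $A\times A$. Kantorovich duality ([Vil], Theorem 5.10) gives functions $u_1,u_2$ on $A$ such that
$$u_1(x)=\max_{y\in A}\bigl(c(x,y)-u_2(y)\bigr),\qquad u_2(y)=\max_{x\in A}\bigl(c(x,y)-u_1(x)\bigr). \tag{2}$$
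It also gives a measure $\gamma$ on $A\times A$, with both marginals equal to the volume on $A$, such that
$$u_1(x)+u_2(y)=c(x,y)\qquad\text{for $\gamma$-almost all }(x,y). \tag{3}$$

Formulas (2) extend $u_1,u_2$ to semiconvex functions on a neighborhood of $A$. The inequality $u_1(x)+u_2(y)\ge c(x,y)$ holds whenever one of the two points lies in $A$.

We use Alexandrov's theorem ([Vil], Theorem 14.1). At almost every point a semiconvex function has a second order expansion, and its gradient has the corresponding first order expansion. Put $f_i=\operatorname{tr}\operatorname{Hess}u_i$. The distributional Laplacian of $u_i$ is the measure
$$\Delta u_i=f_i\,dx+\mu_i,\qquad f_i\ge-C,\qquad\mu_i\ge0\text{ singular}.$$

Call $(x,y)$ a *good pair* if (3) holds, both points are density points of $A$, and these expansions hold for $u_1$ at $x$ and for $u_2$ at $y$. Then $\gamma$-almost all pairs are good.

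**5. Infinitesimal variation of volume.** Let $X=\mathbb FP^{n-1}$. Define a smooth even function $\psi$ on $(-\pi/2,\pi/2)$ by $\psi(0)=0$ and $\psi'=V/V'$ for $r>0$. Put $\psi_m(z)=\psi(d(m,z))$. Then
$$\Delta\psi_m=\psi''+(V''/V')\psi'=1 .$$
The function $V''/V'$ strictly decreases, so $V'(r)=\int_0^rV''>V(r)V''(r)/V'(r)$. Hence $\psi''>0$.

Let $A_t$ be the closed $t$-neighborhood of $A$, and put
$$P(A)=\liminf_{\varepsilon\to+0}\frac{|A_\varepsilon\setminus A|}{\varepsilon}.$$

**Proposition 1.** *Let $\operatorname{diam}A\le2R<\pi/2$.*

a) *We have $P(A)/|A|\ge V'(R)/V(R)$.*

b) *Suppose that equality holds. Then there is a Lipschitz function $u$ near $A$ with $|\nabla u|\le\psi'(R)$ almost everywhere on $A$, such that on each component of the interior of $A$ we have $\nabla u=\nabla\psi_m$ for some point $m$.*

**Proof.** a) Apply Section 4 to
$$c(x,y)=2\psi\bigl(d(x,y)/2\bigr).$$
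Let $(x,y)$ be a good pair, and let $m$ be the midpoint of the shortest segment from $x$ to $y$. For $z$ near $x$ we have $d(z,\sigma_mz)=2d(m,z)$. Therefore
$$c(z,\sigma_mz)=2\psi_m(z),\qquad(\nabla_1c)(z,\sigma_mz)=\nabla\psi_m(z), \tag{4}$$
where $\nabla_1$ is the gradient in the first argument.

The function $u_1(z)+u_2(z')-c(z,z')$ vanishes at $(x,y)$ and is nonnegative for $z\in A$. Since $x$ is a density point of $A$, its differential at $(x,y)$ is zero and its Hessian $Q$ is nonnegative. Take the trace of the form $\xi\mapsto Q(\xi,d\sigma_m\xi)$ on $T_xX$. Since $\sigma_m$ is an isometry, (4) gives
$$f_1(x)+f_2(y)\ge2\Delta\psi_m(x)=2. \tag{5}$$

By (2), $|\nabla u_i|\le\psi'(R+\varepsilon/2)$ almost everywhere on $A_\varepsilon$. Integrate the function $(1-d(\cdot,A)/\varepsilon)_+$ against $\Delta u_i$. We obtain
$$\int_Af_i+\mu_i(A)-C|A_\varepsilon\setminus A|\le\psi'(R+\varepsilon/2)\,\frac{|A_\varepsilon\setminus A|}{\varepsilon}.$$
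Add the two inequalities and let $\varepsilon\to0$:
$$2\psi'(R)P(A)\ge2|A|+\int\bigl(f_1(x)+f_2(y)-2\bigr)d\gamma+\mu_1(A)+\mu_2(A).$$
With (5), this proves a).

b) Now $\mu_1(A)=0$, and (5) is an equality almost everywhere. So $u=u_1$ is semiconvex with bounded Laplacian in the interior of $A$. Hence it is locally $C^{1,1}$ there.

Since $\psi''>0$, the map $(z,m)\mapsto\nabla\psi_m(z)$ is a diffeomorphism of $\{d(z,m)<\pi/2\}$ onto an open subset of $TX$. So the equation $\nabla u(z)=\nabla\psi_{m(z)}(z)$ defines a locally Lipschitz map $z\mapsto m(z)$ on the interior of $A$. For a good pair, $m(x)$ is the midpoint.

Equality in (5) means that $Q$ vanishes on the graph of $d\sigma_m$. As $Q\ge0$, this graph lies in the kernel of $Q$. Pair it with the vectors $(\xi,0)$ and use the second formula in (4). This gives $\operatorname{Hess}u(x)=\operatorname{Hess}\psi_m(x)$, that is, $dm(x)=0$. Thus $m(z)$ is locally constant. $\square$

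**6. Poisson integrals.** We recall some facts about $\mathcal J$; see [FK]. Let $\mathcal G$ be the identity component of the group of linear maps of $\mathcal J$ that preserve the determinant. It is closed under adjoints. It acts transitively on the symmetric space
$$\mathcal M=\{M\in\mathcal J:\ M>0,\ \det M=1\},$$
and $(gM)^{-1}=(g^*)^{-1}M^{-1}$. It also acts on $X$ by $g\cdot p=gp/\operatorname{tr}(gp)$, with Jacobian $(\operatorname{tr}gp)^{-N}$. Consequently
$$\nu_M(A)=\int_A\langle M,p\rangle^{-N}dp,\qquad M\in\mathcal M,$$
is a probability measure, and
$$\nu_{g^*M}(A)=\nu_M(g\cdot A). \tag{6}$$

Fix $e\in X$. Put $Z_0=e-I/n$. Let $Z_1,\dots,Z_{\beta(n-1)}$ be an orthonormal basis of the Peirce space $\{Z:\ eZ+Ze=Z\}$. For a function $F$ on $\mathcal M$, let $\partial_aF$ and $\partial_a^2F$ be the first and second derivatives of $F(\exp tZ_a)$ at $t=0$. Put
$$\mathcal LF=\partial_0^2F+\tfrac12\sum_{a\ge1}\partial_a^2F,\qquad|\partial F|^2=(\partial_0F)^2+\tfrac12\sum_{a\ge1}(\partial_aF)^2 .$$

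**Lemma 2.** *Let $\phi(M)=\nu_M(A)$ and $|A|=V(r)$. Put $b=N\int_A(\langle e,p\rangle-1/n)\,dp$. Then*
$$\partial_0\phi=-b,\qquad\mathcal L\phi=\kappa b,\qquad b\le\tfrac14V'(r)\sin2r .$$

**Proof.** The first two derivatives of $\langle\exp tZ,p\rangle^{-N}$ at $t=0$ are
$$-N\langle Z,p\rangle\qquad\text{and}\qquad N(N+1)\langle Z,p\rangle^2-N\langle Z^2,p\rangle .$$
This gives the first formula.

We may take for $e$ the first diagonal matrix unit. Put $s=\langle e,p\rangle$. From $p^2=p$ we get
$$\langle Z_0^2,p\rangle=(s-1/n)^2+s(1-s),$$
$$\sum_{a\ge1}\langle Z_a,p\rangle^2=2s(1-s),\qquad\sum_{a\ge1}\langle Z_a^2,p\rangle=\beta/2+2\kappa s .$$
So the integrand of $\mathcal L\phi$ is
$$N^2\bigl((s-1/n)^2+s(1-s)\bigr)-N\beta/4-N\kappa s=N\kappa(s-1/n).$$

Finally, among sets of volume $V(r)$ the number $b$ is largest for the ball with center $e$. By (1), the derivative of $\frac14V'(r)\sin2r$ is $N(\cos^2r-1/n)V'(r)$. So for this ball $b=\frac14V'(r)\sin2r$. $\square$

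**7. Sets without orthogonal pairs.** Let $A,B\subset X$ be compact sets of positive volume such that $\langle p,q\rangle\ne0$ for all $p\in A$, $q\in B$. Define smooth functions $r_1,r_2:\mathcal M\to(0,\pi/2)$ by
$$V(r_1(M))=\nu_M(A),\qquad V(r_2(M))=\nu_{M^{-1}}(B).$$

**Lemma 3.** *We have $\limsup(r_1+r_2)\le\pi/2$ as $M\to\infty$ in $\mathcal M$.*

**Proof.** Take a sequence $M=\sum\lambda_ie_i$ tending to infinity, with $\lambda_1\le\dots\le\lambda_n$. Pass to a subsequence along which the frames $(e_i)$ converge and $\lambda_{j+1}/\lambda_j\to\infty$ for some $j$. Let $E$ be the limit of $e_1+\dots+e_j$.

By (6), $\nu_M$ is the image of the volume under a projective map that multiplies $\langle e_i,p\rangle$ by $\lambda_i^{-1}$ and then normalizes the trace. Hence $\nu_M$ concentrates near the set $\{\langle E,p\rangle=1\}$. Likewise $\nu_{M^{-1}}$ concentrates near $\{\langle E,q\rangle=0\}$.

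These two sets are orthogonal to each other. So $A$ misses the first one or $B$ misses the second one. Thus $r_1\to0$ or $r_2\to0$. $\square$

**Proposition 4.** *We have $r_1+r_2\le\pi/2$ on $\mathcal M$. In particular, a compact set of diameter less than $\pi/2$ has volume at most $V(\pi/4)$.*

**Proof.** Put $F=r_1+r_2$. Suppose that $\sup F>\pi/2+\delta$ with $\delta>0$. By Lemma 3, the set $\mathcal K=\{F\ge\pi/2+\delta\}$ is compact.

Put $\tau(M)=\operatorname{tr}M$ and $h=\exp(\lambda\tau)$. The number $\lambda>0$ will be chosen below, independently of $\varepsilon$. For small $\varepsilon>0$, the maximum of $F+\varepsilon h$ on $\mathcal K$ is attained at an interior point $M_0$.

Choose a self-adjoint $g\in\mathcal G$ with $gI=M_0$, and compose all functions with $g$. By (6), this replaces $A,B$ by $g\cdot A$ and $g^{-1}\cdot B$. The maximum is now at $I$, and $\tau$ becomes $\langle M_0,\cdot\rangle$. For every $e$ we have
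$$\mathcal L\tau\ge\langle M_0,Z_0^2\rangle\ge c_0>0,$$
where $c_0$ depends only on $\mathcal K$.

For the new set $A$, choose $e$ from a spectral frame of the traceless matrix $\int_A(p-I/n)\,dp$, corresponding to its largest eigenvalue. Put $t_1=-\partial_0r_1$ and $t_2=\partial_0r_2$. By the choice of $e$,
$$t_1\ge0,\qquad\partial_ar_1=0\quad(a\ge1).$$
The inversion $M\mapsto M^{-1}$ changes the sign of $\partial_a$ and preserves $\mathcal L$. So Lemma 2, the chain rule and (1) give, for $i=1,2$, the bound $4t_i\le\sin2r_i$ and the identity
$$\mathcal Lr_i=\kappa t_i\Bigl(1-\frac{4t_i}{\sin2r_i}\Bigr)-(2N-2)\,t_i^2\cot2r_i-\frac{V''(r_i)}{2V'(r_i)}\sum_{a\ge1}(\partial_ar_i)^2. \tag{7}$$

At the maximum point,
$$t_2=t_1-\varepsilon\partial_0h,\qquad\partial_ar_2=-\varepsilon\partial_ah\quad(a\ge1).$$
The numbers $|\partial r_i|$ and $1/\sin2r_i$ are bounded by a constant that depends only on $\mathcal K$ and the original sets.

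For $i=1$, the first term in (7) is nonnegative and the last term is zero. For $i=2$, the first term is nonnegative unless $-\varepsilon|\partial h|\le t_2<0$. Hence
$$\mathcal LF\ge-(2N-2)\,t_1^2\,(\cot2r_1+\cot2r_2)-C\varepsilon|\partial h|,$$
with $C$ independent of $\lambda$ and $\varepsilon$. Since $r_1+r_2>\pi/2$, we have $\cot2r_1+\cot2r_2<0$. Therefore
$$0\ge\mathcal L(F+\varepsilon h)\ge\varepsilon\lambda h\bigl(c_0+\lambda|\partial\tau|^2-C|\partial\tau|\bigr).$$
This is impossible for $\lambda>C^2/(4c_0)$.

For the last assertion, take $B=A$ and $M=I$. $\square$

**8. Proof of Theorem A.** Put $R=D/2$ and let $0\le t<\pi/4-R$. The set $A_t$ has diameter at most $2(R+t)<\pi/2$. The function $\log|A_t|$ is nondecreasing. By Proposition 1, its lower right derivative is at least $(V'/V)(R+t)$. So the ratio $|A_t|/V(R+t)$ is nondecreasing. By Proposition 4,
$$\frac{|A|}{V(R)}\le\frac{|A_t|}{V(R+t)}\le\frac{V(\pi/4)}{V(R+t)} .$$
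Letting $t\to\pi/4-R$, we get $|A|\le V(R)$.

Suppose that $|A|=V(R)$. Then $|A_t|=V(R+t)$ for all these $t$. Fix one $t>0$ and put $R_1=R+t$. The set $A_t$ gives equality in Proposition 1. Let $u$ be the function from part b). On the open set $W=\{d(\cdot,A)<t\}$ we have $\Delta u=1$. Put
$$\chi_\varepsilon=\min\bigl(1,(t-d(\cdot,A))_+/\varepsilon\bigr).$$
As $\varepsilon\to0$,
$$\int|\nabla\chi_\varepsilon|\,|\nabla u|\ge\int\chi_\varepsilon\to V(R_1),\qquad\limsup\int|\nabla\chi_\varepsilon|\le V'(R_1).$$
Since $|\nabla u|\le\psi'(R_1)=V(R_1)/V'(R_1)$ on $W$, it follows that
$$\int|\nabla\chi_\varepsilon|\,\bigl(\psi'(R_1)-|\nabla u|\bigr)\to0 .$$

Let $W_1$ be a component of $W$, with $\nabla u=\nabla\psi_m$ on it. Then $W_1$ lies in the closed ball $B(m,R_1)$. On every smaller concentric ball, the gradient of the Lipschitz function $\chi_\varepsilon1_{W_1}$ tends to 0 in $L^1$. So $1_{W_1}$ is constant almost everywhere on $B(m,R_1)$, and the constant is 1. Thus $A_t\supset B(m,R_1)$.

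These two sets have equal volume, and $A_t$ is a union of balls of radius $t$. Hence they coincide, which gives $A\subset B(m,R)$. Since $A$ is closed and $|A|=V(R)$, we have $A=B(m,R)$. $\square$

**9. Spaces of higher rank.** We start with a matrix inequality.

**Lemma 5.** *Let $S>0$ be a real symmetric matrix with $\det S=1$. Let $K$ be a real matrix of operator norm at most 1. Put*
$$J_\pm=\Bigl|\det\Bigl(\frac{S+I}2\pm K\,\frac{S-I}2\Bigr)\Bigr| .$$
*Then $J_++J_-\ge2$.*

**Proof.** Put $Z=(S-I)(S+I)^{-1}$. Then $I-Z^2=4S(S+I)^{-2}$, so
$$J_+J_-=|\det(I-(KZ)^2)|\,/\det(I-Z^2).$$
Hua's inequality says that $|\det(I-P^tQ)|^2\ge\det(I-P^tP)\det(I-Q^tQ)$ for contractions $P,Q$. With $P^t=Q=KZ$ it gives
$$|\det(I-(KZ)^2)|\ge\det(I-ZK^tKZ)\ge\det(I-Z^2).$$
Thus $J_+J_-\ge1$. $\square$

Let a compact symmetric space $X$ be embedded in a Euclidean space so that each $\sigma_m$ extends to a linear orthogonal involution. Let $B_m$ be connected $\sigma_m$-invariant neighborhoods of the points $m$, all of the same volume $v_0$. Assume that $\{(m,x):x\in B_m\}$ is open, and that $(m,x)\mapsto(x,\sigma_mx)$ maps it diffeomorphically onto an open set $\mathcal O\subset X\times X$.

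Let $\Omega$ be a manifold with a smooth positive probability density. Consider a smooth family of maps $f_\omega:X\to X$, $\omega\in\Omega$, and put $\tilde f_\omega(m)=\sigma_mf_\omega(m)$. We impose four conditions.

i) For each $x$, the orthogonal projection to $T_xX$ is an injective immersion on $\{y:(x,y)\in\mathcal O\}$.

ii) $\langle f_\omega(m)-f_\omega(m'),\ \tilde f_\omega(m)-\tilde f_\omega(m')\rangle>0$ for $m\ne m'$.

iii) For each $m$, the point $f_\omega(m)$ is uniformly distributed in $B_m$, and $\omega\mapsto f_\omega(m)$ is a submersion on the preimage of $B_m$.

iv) For each $m$, there is a measure-preserving diffeomorphism $\omega\mapsto\omega'$ such that $f_{\omega'}(\sigma_mz)=\sigma_m\tilde f_\omega(z)$ for all $z$.

**Proposition 6.** *Under these conditions, $A\times A\subset\mathcal O$ implies $|A|\le v_0$.*

**Proof.** a) *The transport map.* Apply Section 4 to $c(x,y)=-\langle x,y\rangle$. For a good pair, $-\nabla u_1(x)$ is the projection of $y$ to $T_xX$. By i), $y=T(x)$ is a smooth function of $(x,\nabla u_1(x))$. In the same way $y$ determines $x$.

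Thus $T$ is injective on a subset of full measure, preserves the volume on $A$, and is approximately differentiable almost everywhere. Up to a null set, $A$ is a countable disjoint union of compact sets on which $T$ agrees with $C^1$ maps ([Fed], 3.1.16). The area formula gives $|\det dT|=1$ almost everywhere.

By (2) and (3), $\langle x-x',T(x)-T(x')\rangle\le0$ for any two good pairs. Let $m(x)$ be the midpoint, defined by $T(x)=\sigma_{m(x)}x$ and $x\in B_{m(x)}$. By ii), for each $\omega$ the equation
$$f_\omega(m(x))=x \tag{8}$$
holds for at most one good pair.

Apply the coarea formula to the two projections of the set of solutions $(x,\omega)$, on each $C^1$ piece. By iii) we obtain the Kac–Rice formula
$$1\ge\mathbf E\,\#\{\text{solutions of (8)}\}=\frac1{v_0}\int_A\mathbf E\Bigl[\,|\det(I-df_\omega\circ dm)|\ \Big|\ f_\omega(m(x))=x\Bigr]dx. \tag{9}$$
It remains to show that the integrand is at least 1.

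b) *The Jacobian.* Fix a good pair $(x,y)$ with $|\det dT|=1$ and midpoint $m$. The form
$$[\xi,\eta]=-\langle\xi,\sigma_m\eta\rangle$$
on $T_xX$ is symmetric. It is nondegenerate by i). It is positive when $x=m$, and $B_m$ is connected. So it is a scalar product.

Put $S=\sigma_m\,dT$. The function $u_1(z)+\langle z,y\rangle$ has a minimum at $z=x$. Its Hessian there is $-\langle\xi,dT\eta\rangle=[\xi,S\eta]$. Hence $S$ is symmetric and positive for $[\cdot,\cdot]$, and $\det S=1$.

Let $-2L$ be the differential of $z\mapsto\sigma_m\sigma_zx$ at $z=m$. The map $L:T_mX\to T_xX$ is invertible by the assumption on $\mathcal O$. For $\omega$ satisfying (8), define $K$ by $df_\omega=(I+K)L$. Then
$$\sigma_m\,d\tilde f_\omega=(K-I)L,\qquad S=I-2L\,dm,$$
and therefore
$$I-df_\omega\circ dm=\frac{S+I}2+K\,\frac{S-I}2 .$$

Let $m'\to m$ in ii). This gives $[(I+K)\xi,(I-K)\xi]\ge0$, so $K$ is a contraction for $[\cdot,\cdot]$.

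Condition iv) at $z=m$ gives $f_{\omega'}(m)=x$, and its derivative gives $df_{\omega'}=(I-K)L$. So the conditional distribution of $K$ in (9) is invariant under $K\mapsto-K$. By Lemma 5 the integrand is at least 1. $\square$

**10. Proof of Theorems B–C.** In both cases we take for $B_m$ the open ball of a radius $R$ slightly larger than $D/2$. Then $\mathcal O$ is the set of pairs at distance less than $2R$. We check i)–iv) and let $R\to D/2$. The ambient scalar product is $\operatorname{Re}\operatorname{tr}ab^*$, with norm $\|\cdot\|$.

a) *Groups.* Here $R<\pi/4$ and $\sigma_mz=mz^*m$. For $(x,y)\in\mathcal O$, the Hermitian part of $x^{-1}y$ is positive definite.

It suffices to check i) at $x=I$. Let $g_j=\exp v_j$ with $\ell(v_j)<2R$, $j=1,2$. The matrix $g_1+g_2$ is invertible, so the principal logarithm $Y=\log(g_1^{-1}g_2)$ is defined and analytic in $(v_1,v_2)$. It lies in $\mathfrak g$ for small $v_j$, and hence for all these $v_j$. If $g_1\ne g_2$, then
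$$\operatorname{Re}\operatorname{tr}\bigl((g_2-g_1)Y\bigr)=\operatorname{Re}\operatorname{tr}\bigl((g_1+g_2)\,Y\tanh(Y/2)\bigr)<0,$$
because $Y\tanh(Y/2)$ is nonzero and negative semidefinite. So the projection to $\mathfrak g$ is injective. It is an immersion because $\operatorname{Re}\operatorname{tr}(g_1Y^2)<0$ for all nonzero $Y\in\mathfrak g$.

Let $\Omega$ consist of two copies of $B_I$ with normalized Haar measure. Put $f_h(m)=mh$ on the first copy and $f_h(m)=hm$ on the second. Then $\tilde f_h(m)$ is $mh^{-1}$ or $h^{-1}m$, and iii) is clear.

With $\delta=m-m'$, the scalar product in ii) is $\operatorname{Re}\operatorname{tr}(\delta^*\delta h^2)$ or $\operatorname{Re}\operatorname{tr}(\delta\delta^*h^2)$. Both are positive.

For iv), send $h$ in the first copy to $mhm^{-1}$ in the second, and send the second copy back by the inverse map. This proves Theorem B.

b) *Grassmannians.* Here $\rho=\sin R<1-1/\sqrt2$. Represent a subspace with orthogonal projector $p$ by the reflection $m=2p-I$. Then $\sigma_mz=mzm$, and the midpoint of $(x,y)\in\mathcal O$ is $\operatorname{sign}(x+y)$.

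The projection of $y$ to $T_xX$ is $s=(y-xyx)/2$. All angles between $x$ and $y$ are less than $\pi/4$, so $y=s+x\sqrt{I-s^2}$. This gives i).

Let $\Omega=\mathrm U(n)$ with Haar measure. For $U\in\Omega$ put
$$w=\rho\bigl((I-p)Up+pU^*(I-p)\bigr),\qquad a=m(I-2w^2),\qquad b=2w\sqrt{I-w^2}.$$
Since $w$ anticommutes with $m$, the matrix $f_U(m)=a+b$ is a point of the Grassmannian. Also $\tilde f_U(m)=a-b=f_{-U}(m)$. So iv) holds with $U'=-mUm$.

Let $\lambda_j$ be the squared singular values of the block $(I-p)Up$. They are the squared sines of the Jordan angles between $m$ and a uniformly distributed subspace. Their density on $[0,1]^k$ is the classical Jacobi density
$$\mathrm{const}\cdot\prod_j\lambda_j^{\,n-2k}\prod_{i<j}(\lambda_i-\lambda_j)^2. \tag{10}$$
The squared sines of the angles between $m$ and $f_U(m)$ are $\rho^2\lambda_j$. The density (10) is homogeneous, and the distribution of $f_U(m)$ is invariant under the stabilizer of $m$. Hence $f_U(m)$ is uniform in $B_m$. The map $U\mapsto(I-p)Up$ is a submersion over the blocks of operator norm less than 1, and these blocks are smooth coordinates on $B_m$. This gives iii).

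For ii) we must show that $\|b-b'\|<\|a-a'\|$, where the primes refer to $m'\ne m$. Write $U=H+E$ with $H^*=H$ and $E^*=-E$. Then
$$2w/\rho=H-mHm+Em-mE .$$
Put $\delta=m-m'$ and $Q=E-\frac12(m+m')H$. It follows that
$$2(w-w')/\rho=Q\delta+\delta Q^* .$$
Since $H^2+E^*E=I$, the operator norm of $Q$ is at most $\sqrt2$. So $\|w-w'\|\le\sqrt2\,\rho\|\delta\|$.

A real function that is Lipschitz on the union of the spectra of two Hermitian matrices satisfies the same Lipschitz bound on these matrices in the norm $\|\cdot\|$. The function $2t\sqrt{1-t^2}$ has Lipschitz constant 2 on $[-\rho,\rho]$. Also $m=\operatorname{sign}a$, and the eigenvalues of $a$ and $a'$ have modulus at least $1-2\rho^2$. Therefore
$$\|b-b'\|\le2\sqrt2\,\rho\|\delta\|<(1-2\rho^2)\|\delta\|\le\|a-a'\| .$$
The middle inequality is the condition $\rho<1-1/\sqrt2$. This proves Theorem C. $\square$

**11. Some examples.** a) *Pure quantum states.* Let $c>0$, and suppose that a set of unit vectors in $\mathbb C^n$ satisfies $|\langle x,y\rangle|\ge c$ for all pairs. By Theorem A its measure is at most $((1-c)/2)^{n-1}$.

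b) *Real lines.* A set of diameter $D<\pi/3$ in $\mathbb RP^{n-1}$ lifts isometrically to the sphere. In that range Theorem A follows from the spherical inequality. Three coplanar lines at angles $\pi/3$ show that lifting fails from $D=\pi/3$ on.

c) *The group $\mathrm U(n)$.* Suppose that for all $x,y\in A$ the spectrum of $x^{-1}y$ lies in the arc $|\arg z|\le D$, where $D<\pi/2$. Then $|A|$ is at most the probability that a Haar unitary matrix has its spectrum in the arc $|\arg z|\le D/2$.

d) *Grassmannians.* By (10), the bound in Theorem C is $\sin^{2k(n-k)}(D/2)$.

**12. Some references.** a) The isodiametric inequality is due to Bieberbach and Urysohn in $\mathbb R^n$, and to E. Schmidt on the sphere and in hyperbolic space. Böröczky and Sagmeister [BS] prove it by two-point symmetrization. That method needs reflections that exchange two half-spaces, and projective spaces have none. I know of no earlier proof of Theorems A–C outside cases that reduce to the constant curvature results.

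b) For $\mathbb F=\mathbb R$, the last assertion of Proposition 4 is the bound in Witsenhausen's problem [Wit] predicted by Kalai's double cap conjecture [Kal]. The real orthogonality inequality and this conjecture are treated by Ibiapina, Gomes, Pio, Belo and Ferreira [IGPBF], and no novelty is claimed for that case. The complex version of the conjecture appears in [Mon]. The proof in Section 7 is included so that one argument covers all four algebras. Its maximum principle is modeled on Borell's proof of the Ehrhard inequality [Bor]. The identity for $\mathcal L\phi$ in Lemma 2 is an equation of Hua type.

c) Mondino and Spadaro [MS] and Kwong [Kw] bound the ratio of perimeter to volume by the radius of an enclosing ball. Proposition 1 uses half the diameter, which can be smaller. The isoperimetric problem in $\mathbb RP^{n-1}$ was solved by Viana [Via]. Our proof does not need to know the isoperimetric regions.

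d) The use of optimal transport and Alexandrov Hessians for volume inequalities follows McCann and [CMS]. Describing a monotone set by midpoints and differences is Minty's device. The form $[\cdot,\cdot]$ in Section 9 comes from the pseudo-Riemannian metric of Kim and McCann; see [KMW].

e) **Conjecture.** Theorem C holds for all $D<\pi/2$. For $k=1$ this follows from Theorem A and the spherical inequality.
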